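\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bn}{\mathbb{N}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Degree, Hilbert function and regularity of lattice ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

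\begin{abstract}
The degree $D$ of a lattice ideal governs the asymptotic growth of its affine
Hilbert function, and O'Carroll, Planas-Vilanova and Villarreal computed it from
a torsion group and a volume. We make their theorem effective, with a threshold
that is linear in $D$. Let $r$ be the height of the ideal and let $d$ be the
Krull dimension of the homogenized quotient ring. Over any field, the affine
Hilbert function is a polynomial from $5\min\{d,r\}^2D$ on, and this number also
bounds the Castelnuovo--Mumford regularity. For fixed $d$ and large $D$ the bound
improves to $(20d+o(1))D$. The linear order is optimal, whereas the earlier
general bounds can be cubic in $D$ in a fixed dimension. We deduce linear bounds
for the size and structure thresholds of iterated sumsets, a cubic bound for the
regularity of a toric ideal in terms of its degree alone, and the Eisenbud--Goto
inequality for projective toric varieties of dimension at least $14$ whose
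polytope is centrally symmetric.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Fix a field $K$ and put $S=K[t_1,\ldots,t_s]$. The {\it affine Hilbert function\/}
of an ideal $I\subset S$ is $H_I^a(i)=\dim_K(S_{\leq i}/I_{\leq i})$, where the
subscript selects the polynomials of degree at most $i$. If $k=\dim(S/I)$, then
$H_I^a$ eventually agrees with a polynomial of degree $k$, and the {\it degree\/}
of $S/I$ is
$$
\deg(S/I)=k!\lim_{i\rightarrow\infty}H_I^a(i)/i^k .
$$

To a {\it lattice\/} $\cl$, that is, a subgroup of $\bz^s$, one attaches the
{\it lattice ideal\/} $I(\cl)=(t^{a^+}-t^{a^-}\mid a\in\cl)$. If $\cl$ has rank
$r$, then $S/I(\cl)$ has dimension $k=s-r$. Write $T(\cdot)$ for the torsion
subgroup, identify the quotient of $\bz^s/\cl$ by its torsion with $\bz^k$, and
let $\nu_1,\ldots,\nu_s\in\bz^k$ be the images of the unit vectors. The main
theorem of O'Carroll, Planas-Vilanova and Villarreal \cite[Theorem~4.6]{OPV} can
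be stated as
\begin{equation}\label{opv}
\deg(S/I(\cl))=|T(\bz^s/\cl)|\;k!\,\vol(\conv(0,\nu_1,\ldots,\nu_s)),
\end{equation}
the volume being $1$ if $k=0$. For the toric case see also \cite{Kho} and
\cite[Theorem~4.16]{Stu1}. Formula~\eqref{opv} is asymptotic: it says that the
$k$-th difference of $H^a_{I(\cl)}$ is eventually equal to the right-hand side,
but it does not say when. We show that this happens after a number of steps
proportional to the degree itself.

After homogenization, the question concerns a standard graded lattice ring $R$ in
$n=s+1$ variables, of dimension $d=k+1$, codimension $r$ and degree $D$. The
threshold is controlled by the Castelnuovo--Mumford regularity $\reg(R)$. Let
$\Delta$ be the largest absolute value of an $r\times r$ minor of a basis matrix
of the homogenized lattice; one has $\Delta\leq D$. For toric ideals, the best
general estimates known to us are the following.
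\begin{itemize}
\item The regularity is at most $nrD/2$; see Sturmfels \cite[Theorem~4.5]{Stu2}
and Peeva and Sturmfels \cite[(7.2)]{PS}.
\item The Hilbert function is a polynomial from $n^2\Delta-n+1$ on, by Granville,
Smith and Walker \cite{GSW}.
\item For $D\geq2$ the regularity is at most $D^D(D-1)$, by Caviglia and Hilmer
\cite{CH}.
\end{itemize}
In a fixed dimension $n$ can be as large as $D$, so the first two estimates can
be cubic in $D$. The expected bound is linear. The Eisenbud--Goto conjecture
\cite{EG} predicts $\reg(R)\leq D-r$ for graded prime ideals without linear
forms. It is false in general \cite{MP}, but open for toric ideals. It is known
for curves \cite{GLP}, for toric ideals of height $2$ \cite{PS}, and for some
classes of simplicial toric rings (see \cite{GGG} and its references). When the
polytope is a simplex, bounds linear in $D$ were found by Hoa and St\"uckrad
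\cite{HS} and by Curran and Goldmakher \cite{CG}.

We now describe the paper. Section~\ref{prelim} collects standard tools. In
Section~\ref{monomial-section} a triangulation is used to degenerate $R$ to a
direct sum of $D$ monomial ideals in $d$ variables
(Proposition~\ref{decomposition}). This extends the decomposition used in
\cite{HS} for a simplex, and it reproves \eqref{opv}.

Section~\ref{generators-section} bounds the generators of these monomial ideals
(Proposition~\ref{generators}). Two ideas from integer programming enter here.
One is the circuit argument of \cite{CGST}, which also underlies
\cite{Stu2,GSW}; it was combined with sparsity in \cite{LPSX}, at the cost of a
logarithmic factor. The other is the principle of Aliev, Celaya, Henk and
Williams \cite{ACHW,ACH} that an integer vertex with large support is close to
the real optimum; see also \cite{AAJO}. We prove the form of this principle that
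we need.

The main results are in Section~\ref{regularity-section}. Set
\begin{equation}\label{defB}
\rho=\min\{r,5d\},\qquad
B=\min\big\{\rho d\Delta,\ \ 2r^2D,\ \ 4\rho D+22^d\Delta^{2/3}\big\}.
\end{equation}

\medskip
\noindent{\bf Theorem~\ref{main-graded}.} {\it Let $R$ be the quotient of a
polynomial ring over $K$ by a nonzero standard graded lattice ideal $I$.
\begin{itemize}
\item[\rm(a)] $\reg(R)\leq B$.
\item[\rm(b)] $\dim_KR_i$ is given by the Hilbert polynomial for $i\geq B-d+1$.
\item[\rm(c)] $I$ is generated in degrees at most $10dD+d$.
\end{itemize}}
\medskip

For arbitrary lattices this gives the effective form of \eqref{opv}.

\medskip
\noindent{\bf Theorem~\ref{main-affine}.} {\it Let $\cl\subset\bz^s$ be a lattice
of rank $r\geq1$, let $k=s-r$, let $D$ be the right-hand side of \eqref{opv}, and
set
$$
N=\min\big\{5\min\{k+1,r\}^2D,\ \ 20(k+1)D+22^{k+1}D^{2/3}\big\}.
$$
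Then $H^a_{I(\cl)}(i)$ is a polynomial in $i$ for $i\geq N-k$, and
$$
\sum_{j=0}^k(-1)^j\binom kjH^a_{I(\cl)}(i-j)=D\qquad\text{for all }i\geq N.
$$}

No number smaller than $D-1$ can replace $N$ (Example~\ref{sharp}). Thus the
order of growth in $D$ is determined in every dimension. The statement one would
most like to have is $\reg(R)\leq D-1$, with threshold $D-1$, for all lattice
ideals. We neither prove nor disprove it in general. Our bound exceeds $D$ by a
factor of at most $5d^2$, and by a factor of at most $20d+o(1)$ when $d$ is fixed
and $D\rightarrow\infty$.

In Section~\ref{applications-section} we obtain that optimal statement whenever
$D>5d^2\Delta$, and we prove the Eisenbud--Goto inequality for centrally
symmetric polytopes of dimension at least $14$ (Corollary~\ref{symmetric}). We
also replace the bound of \cite{CH} by $2D^3$ (Corollary~\ref{cubic}), and we
bound both sumset thresholds of \cite{GSW} linearly in the volume
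(Corollary~\ref{sumsets}).

Background can be found in \cite{MS,Stu1} for lattice ideals, monomial ideals and
triangulations, and in \cite{Eis} for regularity.

\section{Preliminaries}\label{prelim}

Nothing in this section is new, but we include the short proofs. The unit vectors
of $\br^n$ are $\be_1,\ldots,\be_n$. For $F\subset[n]=\{1,\ldots,n\}$ we put
$\be_F=\sum_{j\in F}\be_j$, and we regard $\br^F$ as a coordinate subspace of
$\br^n$. For a vector $x$, the symbol $|x|$ denotes the sum of its entries.

\subsection*{Homogeneous lattices}
The following notation is in force throughout. Let $\cm\subset\bz^n$ be a lattice
of rank $r\geq1$ with $|z|=0$ for all $z\in\cm$. Put $d=n-r$,
$S'=K[t_1,\ldots,t_n]$ and $R=S'/I(\cm)$. Let
$\varphi\colon\bz^n\rightarrow G=\bz^n/\cm$ be the quotient map and let
$Q=\varphi(\bn^n)$. Then $R$ is the semigroup ring $K[Q]$
\cite[Theorem~7.3]{MS}. The {\it degree\/} of $p=\varphi(x)$ is $|p|=|x|$. A
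{\it representation\/} of $p$ is a vector $x\in\bn^n$ with $\varphi(x)=p$. The
regularity $\reg(R)$ is the maximum of $m-i$ over the pairs with
$\Tor_i^{S'}(R,K)_m\neq0$, and $\reg(I(\cm))=\reg(R)+1$.

Put $q=|T(G)|$, identify $G/T(G)$ with $\bz^d$, and write $\bar p\in\bz^d$ for
the image of $p\in G$. Let $A$ be the $d\times n$ matrix with columns
$v_j=\overline{\varphi(\be_j)}$. Its real kernel is spanned by $\cm$, and some
linear form takes the value $1$ on every $v_j$. For a $d$-subset $\tau$ of $[n]$
set
$$
\delta(\tau)=q\,|\det(v_j\mid j\in\tau)|,
$$
and call $\tau$ a {\it basis\/} if $\delta(\tau)>0$. In that case $\delta(\tau)$
is the index of $\varphi(\bz^\tau)$ in $G$, which is the absolute value of the
complementary $r\times r$ minor of a basis matrix of $\cm$. We define
$$
\Delta=\max_\tau\delta(\tau),\qquad
\Delta_i=\max_{\tau\not\ni i}\delta(\tau),\qquad
D=q\,d!\,\vol(\conv(0,v_1,\ldots,v_n)).
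$$
Clearly $\Delta_i\leq\Delta\leq D$. Proposition~\ref{decomposition} will confirm
that $D$ is the degree of $R$.

A vector $c$ {\it conforms\/} to a vector $g$ if $c_jg_j>0$ whenever $c_j\neq0$.

\begin{lemma}[{cf. \cite[Chapter~4]{Stu1}}]\label{circuits}
{\rm(a)} Let $\sigma$ be a basis and let $g\in\ker(A)$ have $\ell$ nonzero
entries outside $\sigma$. Then $g$ is a positive linear combination of at most
$\ell$ vectors $c\in\cm$, each of which conforms to $g$ and satisfies
$|c^+|\leq D$ and $|c_i|\leq\Delta_i$ for all $i$.

{\rm(b)} $\Delta_1+\cdots+\Delta_n\leq2rD$.
\end{lemma}

\begin{proof}
Let $\tau$ be a $(d+1)$-set containing a basis. By Cramer's rule, the line
$\ker(A)\cap\br^\tau$ is spanned by a vector $c=c(\tau)$ with entries
$c_i=\pm\delta(\tau\setminus i)$ for $i\in\tau$. It lies in $\cm$, being $q$
times an integer vector of $\ker(A)$.

The cones spanned by $\{v_j\}_{j\in\tau\setminus i}$, for the indices $i$ with
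$c_i>0$, have disjoint interiors. Indeed, a common interior point for $i$ and
$i'$ would give a multiple of $c$ with opposite signs at $i$ and $i'$. Adding the
volumes of the corresponding simplices with apex $0$ gives $|c^-|=|c^+|\leq D$.

(a): The vectors of $\ker(A)$ that conform to $g$ form a pointed cone of
dimension at most $\ell$. Its extreme rays are spanned by vectors of minimal
support, and each of these is a multiple of some $c(\tau)$. Apply
Carath\'eodory's theorem.

(b): For each $i$ with $\Delta_i>0$, choose a vector $\pm c(\tau)$ whose $i$-th
entry is $\Delta_i$. For the other $i$ choose the zero vector. The $n\times n$
matrix with these columns has rank at most $r$. Its eigenvalues have modulus at
most $2D$, because its columns have $1$-norm at most $2D$. Hence its trace is at
most $2rD$.
\end{proof}

\subsection*{Volumes}
The volume of a zonotope $\sum_j[0,z_j]\subset\br^m$ is the sum of the absolute
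values of the $m\times m$ minors of the matrix with columns $z_j$ \cite{She}. We
use this together with a version of Blichfeldt's principle.

\begin{lemma}\label{packing}
Let $W\subset[n]$ contain a basis. Let $\Omega\subset\br^W$ be a bounded Borel
set in which no two distinct points differ by an element of $\cm$. If $A\Omega$
lies in a compact set $Z\subset\br^d$, then $\vol(\Omega)\leq q\vol(Z)$.
\end{lemma}

\begin{proof}
For $\theta\in[0,1)^W$, the vectors $x\in\bz^W$ with $x+\theta\in\Omega$ have
distinct images in $G$. So there are at most $q\,\chi(A\theta)$ of them, where
$\chi(\xi)$ is the number of points of $Z\cap(\xi+\bz^d)$. Integrating their
number over $\theta$ gives $\vol(\Omega)$. The matrix $A$ induces a continuous
surjective homomorphism $\br^W/\bz^W\rightarrow\br^d/\bz^d$, which preserves Haar
probability measure. Hence the integral of $\chi(A\theta)$ is $\vol(Z)$.
\end{proof}

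\subsection*{Monomial ideals}
We need two facts about multigraded Betti numbers.

\begin{lemma}\label{betti}
Let $J$ be a monomial ideal with $\Tor_j(J,K)_\alpha\neq0$.
\begin{itemize}
\item[\rm(a)] $t^\alpha$ is the least common multiple of $j+1$ minimal generators
of $J$.
\item[\rm(b)] For each $i\in\supp(\alpha)$ there is
$F\subset\supp(\alpha)\setminus\{i\}$ with $t^{\alpha-\be_F}\in J$ and
$t^{\alpha-\be_F-\be_i}\notin J$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) comes from the Taylor resolution. By \cite[Theorem~1.34]{MS}, the
simplicial complex $\{F\subset\supp(\alpha)\mid t^{\alpha-\be_F}\in J\}$ has
nonzero reduced homology. So it is not a cone with apex $i$, which is (b).
\end{proof}

\section{From lattice rings to monomial ideals}\label{monomial-section}

Here we replace $R$ by a sum of monomial ideals that has the same Hilbert
function and at least the same Betti numbers.

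Let $C$ be the cone spanned by $v_1,\ldots,v_n$. Fix a generic vector $w\in\br^n$
and put
$$
\psi(\xi)=\min\{\langle w,y\rangle\mid y\geq0,\ Ay=\xi\}\qquad(\xi\in C).
$$
The regular triangulation defined by $w$ is a set $\Sigma$ of bases whose cones
cover $C$ and have disjoint interiors. A vector $y\geq0$ satisfies
$\langle w,y\rangle=\psi(Ay)$ if and only if its support lies in a member of
$\Sigma$ \cite[Chapter~8]{Stu1}. Note that $\sum_{\sigma\in\Sigma}\delta(\sigma)=D$.

Choose $\varepsilon$ in the interior of $C$ with two properties: its coordinates
in every basis have absolute value less than $1/\Delta$, and no point of
$\varepsilon+\bz^d$ lies on a hyperplane spanned by columns of $A$.

Let $\sigma\in\Sigma$. For $p\in G$, let $y^\sigma(p)\in\br^\sigma$ be the vector
of coordinates of $\bar p$ in the basis $\{v_i\}_{i\in\sigma}$, so that
$|y^\sigma(p)|=|p|$. Let $\Pi_\sigma$ be the set of $\pi\in G$ such that all
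coordinates of $\bar\pi+\varepsilon$ in this basis lie in $(0,1)$. It is a set of
coset representatives for $\varphi(\bz^\sigma)$ in $G$, so it has
$\delta(\sigma)$ elements. The entries of $y^\sigma(\pi)$ have denominator at
most $\Delta$, and therefore
\begin{equation}\label{unit}
y^\sigma(\pi)\in[0,1]^\sigma\quad\text{and}\quad0\leq|\pi|\leq d
\qquad\text{for }\pi\in\Pi_\sigma.
\end{equation}

\begin{definition}
For $\sigma\in\Sigma$ and $\pi\in\Pi_\sigma$, let $J_{\sigma,\pi}$ be the
monomial ideal of $S_\sigma=K[t_i\mid i\in\sigma]$ spanned by the $t^\alpha$,
$\alpha\in\bn^\sigma$, with $\pi+\varphi(\alpha)\in Q$. It may be the unit ideal.
\end{definition}

\begin{proposition}\label{decomposition}
{\rm(a)} The $D$ ideals $J_{\sigma,\pi}$ are nonzero, and
$$
\dim_KR_i=\sum_{\sigma\in\Sigma}\ \sum_{\pi\in\Pi_\sigma}
\dim_K(J_{\sigma,\pi})_{i-|\pi|}\qquad\text{for all }i\in\bz.
$$
In particular $R$ has degree $D$.

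{\rm(b)} If $\Tor_i^{S'}(R,K)_m\neq0$, then $m=|\pi|+|\alpha|+i-j$ for some
$\sigma,\pi,\alpha$ and $0\leq j\leq i$ with
$\Tor_j^{S_\sigma}(J_{\sigma,\pi},K)_\alpha\neq0$.
\end{proposition}

\begin{proof}
(a): For $p\in Q$, the point $\bar p+\varepsilon$ lies in the cone of exactly one
$\sigma\in\Sigma$, and in its interior. Hence $p=\pi+\varphi(\alpha)$ for a
unique triple $\sigma\in\Sigma$, $\pi\in\Pi_\sigma$, $\alpha\in\bn^\sigma$. This
gives the formula.

Since $A\be_\sigma$ is interior to $C$, it is a combination of all the $v_j$ with
positive rational coefficients. Clearing denominators and multiplying by $q$, we
find an integer $h\geq1$ such that $\varphi(h\be_\sigma)$ has a representation
with full support. Adding a large multiple of this element to $\pi$ gives an
element of $Q$. So $J_{\sigma,\pi}\neq0$. A nonzero ideal of $S_\sigma$ has
dimension $d$ and multiplicity $1$ as a module, which proves the last assertion.

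(b): Fix $b\in G$. The part of degree $b$ of the Koszul complex of
$t_1,\ldots,t_n$ on $R$ has a basis of symbols $[F]$, one for each $F\subset[n]$
with $b-\varphi(\be_F)\in Q$. Its differential is
$\partial[F]=\sum_{j\in F}\pm[F\setminus j]$. Give $[F]$ the weight
$$
f(F)=\psi(\bar b-A\be_F+\varepsilon)+\langle w,\be_F\rangle.
$$
Let $y$ attain the minimum that defines $\psi(\bar b-A\be_F+\varepsilon)$. Its
support is the basis $\sigma$ attached in (a) to $b-\varphi(\be_F)$. For
$j\in F$, the vector $y+\be_j$ is feasible for the minimum that occurs in
$f(F\setminus j)$. Thus $f(F\setminus j)\leq f(F)$. Equality holds if and only if
$\sigma\cup\{j\}$ lies in a member of $\Sigma$, that is, if and only if
$j\in\sigma$.

So the weights filter the complex. The associated graded complex is the part of
degree $b$ of the Koszul complex of
$$
M=\textstyle\bigoplus_{\sigma,\pi}J_{\sigma,\pi}(-\pi),
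$$
where $t_j$ acts as zero on $J_{\sigma,\pi}$ for $j\notin\sigma$. Consequently
$$
\dim_K\Tor_i^{S'}(R,K)_b\leq\dim_K\Tor_i^{S'}(M,K)_b.
$$
Finally, $\Tor^{S'}(J_{\sigma,\pi},K)$ is the tensor product of
$\Tor^{S_\sigma}(J_{\sigma,\pi},K)$ with an exterior algebra whose generators
have homological degree $1$ and internal degree $1$.
\end{proof}

\section{Generators of the monomial ideals}\label{generators-section}

In this section $\sigma\in\Sigma$ and $\pi\in\Pi_\sigma$ are fixed. We give two
estimates for a minimal generator of $J_{\sigma,\pi}$, in terms of the support of
a representation. The first increases linearly with the size of the support, and
the second decreases exponentially.

\begin{proposition}\label{generators}
Let $t^\gamma$ be a minimal generator of $J_{\sigma,\pi}$. Put $V=\supp(\gamma)$,
$p=\pi+\varphi(\gamma)$ and $y=y^\sigma(p)=y^\sigma(\pi)+\gamma$. Let $u$ be the
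lexicographically smallest representation of $p$, and let $\ell$ be the number of
its nonzero entries outside $\sigma$. Then
\begin{itemize}
\item[\rm(a)] $y_i\leq\ell\Delta_i$ for $i\in V$, and
$\sum_{i\in V}y_i\leq\ell D$;
\item[\rm(b)] $\sum_{i\in V}y_i\leq d\,11^d\,(3/5)^\ell\,\Delta$.
\end{itemize}
\end{proposition}

\begin{proof}
By minimality, $p-\varphi(\be_i)\notin Q$ for $i\in V$. In other words,
\begin{equation}\label{vanish}
\text{every representation of $p$ vanishes on $V$.}
\end{equation}

(a): Write $y-u=\sum_h\lambda_hc^h$ as in Lemma~\ref{circuits}(a), with at most
$\ell$ terms. If $\lambda_h\geq1$, then each entry of $u+c^h$ lies between the
corresponding entries of $u$ and $y$. So $u+c^h$ is a representation of $p$, and
$c^h$ vanishes on $V$ by \eqref{vanish}. Hence
$y_i=\sum_{\lambda_h<1}\lambda_hc^h_i$ for $i\in V$, and both inequalities
follow.

(b): Put $W=\sigma\cup\supp(u)$ and $m_j=u_j+1$ for $j\in W$, and write
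$m_\tau=\prod_{j\in\tau}m_j$. Note that $m_j=1$ for $j\in V$. Let
$x=\sum_{i\in V}y_i\be_i$. For $L>0$ consider
$$
\Omega=\prod_{j\in W}[0,m_j)+[0,L]\,x\ \subset\ \br^W .
$$
Suppose that $z\in\cm$ is a difference of two points of $\Omega$. After a change
of sign, $z=\eta+\lambda x$ with $\lambda\geq0$ and $|\eta_j|<m_j$ for all
$j\in W$. As $z$ is integral, $z_j\geq0$ for $j\in V$ and $|z_j|\leq u_j$ for
$j\notin V$. So $u+z$ is a representation of $p$, and $z$ vanishes on $V$ by
\eqref{vanish}. Then $u-z$ is a representation as well, and the choice of $u$
forces $z=0$. Thus Lemma~\ref{packing} applies to $\Omega$.

The volume of $\Omega$ is $(1+L|x|)\,m_W$. The set $A\Omega$ lies in the zonotope
$Z$ generated by the vectors $m_jv_j$, $j\in W$, and $LAx$. From $Ay=Au$ we get
$$
Ax=\sum_{j\in W\setminus V}(u_j-y_j)v_j,
$$
where $|u_j-y_j|\leq m_j$ by \eqref{unit}. Substitute this in the minors that
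involve $LAx$. Each $d$-subset $\tau$ of $W$ then arises at most $d$ times, and
so
$$
(1+L|x|)\,m_W\leq q\vol(Z)\leq(1+Ld)\sum_{\tau\subset W}\delta(\tau)\,m_\tau .
$$
Divide by $L\,m_W$ and let $L\rightarrow\infty$. There are
$\binom dh\binom\ell h$ sets $\tau$ with exactly $h$ elements outside $\sigma$.
For these $m_\tau/m_W\leq2^{h-\ell}$, since $m_j\geq2$ on $W\setminus\sigma$.
Using $\binom\ell h\leq5^h(6/5)^\ell$, we obtain
$$
|x|\leq d\Delta\sum_h\binom dh\binom\ell h2^{h-\ell}
\leq d\Delta\Big(\frac35\Big)^{\ell}\sum_h\binom dh10^h
=d\,11^d\Big(\frac35\Big)^\ell\Delta,
$$
which is (b).
\end{proof}

\begin{corollary}\label{generators-cor}
With the same notation, and $\rho=\min\{r,5d\}$, one has $|\gamma|\leq\rho D$ and
$y_i\leq\min\{\rho\Delta,\,r\Delta_i\}$ for $i\in V$. If $\gamma\neq0$, then
$(5/3)^\ell\leq22^d\Delta$.
\end{corollary}

\begin{proof}
We have $\ell\leq n-d=r$ and $|\gamma|\leq\sum_{i\in V}y_i$. So part (a) of the
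proposition always gives $y_i\leq r\Delta_i$, and it gives the bounds involving
$\rho$ when $\ell\leq5d$. If $\ell>5d$, then $\rho=5d$, and part (b) gives
$\sum_{i\in V}y_i\leq d\Delta$ because $11\cdot3^5<5^5$. If $\gamma\neq0$, then
$\sum_{i\in V}y_i\geq1$, and the last assertion follows from (b) and $d\leq2^d$.
\end{proof}

\section{The regularity and Hilbert function of lattice ideals}
\label{regularity-section}

A Betti multidegree of $J_{\sigma,\pi}$ is a least common multiple of generators,
so a priori it could be $d$ times as large as a generator. The next lemma shows
that the true factor is at most $4$, up to a term of lower order. The idea is
that three representations of the same element cannot be far apart in three
different directions, since the triangle they span would then pass close to a
fourth one.

\begin{lemma}\label{triangle}
If $\Tor_j^{S_\sigma}(J_{\sigma,\pi},K)_\alpha\neq0$ for some $j$, then
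$$
|\alpha|+d\leq4\rho D+22^d\Delta^{2/3}.
$$
\end{lemma}

\begin{proof}
Put $b=\pi+\varphi(\alpha)$ and $Y=\lfloor2\cdot11^d\Delta^{2/3}\rfloor-1$. Then
\begin{equation}\label{Y}
\binom{Y+2}2>\frac{(Y+1)^2}2\geq121^d\Delta^{4/3}
\quad\text{and}\quad d(Y+1)\leq22^d\Delta^{2/3}.
\end{equation}
For $i\in\supp(\alpha)$ choose $F_i$ as in Lemma~\ref{betti}(b), and choose a
minimal generator $t^{\gamma^i}$ that divides $t^{\alpha-\be_{F_i}}$. Necessarily
$\gamma^i_i=\alpha_i$. Let $u^i$ and $\ell_i$ be attached to $\gamma^i$ as in
Proposition~\ref{generators}. Then
$$
x^i=u^i+\alpha-\gamma^i
$$
is a representation of $b$ with $x^i\geq\be_{F_i}$. By the choice of $F_i$,
\begin{equation}\label{forbidden}
\text{no representation $x$ of $b$ satisfies $x\geq\be_{F_i}+\be_i$.}
\end{equation}

\smallskip
\noindent{\sc Claim.} {\it There is no $3$-subset of $\supp(\alpha)$ such that
$x^i_h\geq Y$ for all distinct $i,h$ in it.}
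\smallskip

Suppose that $\{1,2,3\}$, say, is such a subset. Let $W$ be the union of $\sigma$
and the supports of $x^1,x^2,x^3$, and put
$\Lambda=[0,\frac12)^\sigma\times[0,1)^{W\setminus\sigma}$. For $m\in\bn^3$ with
$|m|=Y$ let
$$
\Lambda_m=\frac{m_1x^1+m_2x^2+m_3x^3}{2Y}+\Lambda .
$$
Assume that for some $m\neq m'$ a point of $\Lambda_m$ and a point of
$\Lambda_{m'}$ differ by a vector $z\in\cm$, possibly zero. Then
$$
z=\lambda_1x^1+\lambda_2x^2+\lambda_3x^3+\eta,\qquad
\lambda_i=(m_i-m_i')/(2Y),
$$
where $|\eta_h|<\frac12$ on $\sigma$ and $|\eta_h|<1$ elsewhere. The $\lambda_i$
have sum zero. Exchanging $m$ with $m'$ and permuting $1,2,3$ if necessary, we
may assume that $\lambda_1<0\leq\lambda_2,\lambda_3$. Then
$\frac1{2Y}\leq\lambda_2+\lambda_3=-\lambda_1\leq\frac12$. Consider the integer
vector
$$
x=x^1+z=(1+\lambda_1)x^1+\lambda_2x^2+\lambda_3x^3+\eta .
$$
All its entries exceed $-1$, so it is a representation of $b$. Its entries on
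$F_1$ exceed $\frac12-\frac12=0$, and
$x_1>(\lambda_2+\lambda_3)Y-\frac12\geq0$. This contradicts \eqref{forbidden}.

Hence the boxes $\Lambda_m$ are disjoint and Lemma~\ref{packing} applies to their
union. Each box has volume $2^{-d}$, and $A$ maps each of them into the zonotope
$\frac12\bar b+A[0,1]^W$. With $\ell=\max\{\ell_1,\ell_2,\ell_3\}$, we get
$$
\binom{Y+2}2\leq2^d\sum_{\tau\subset W}\delta(\tau)
\leq2^d\binom{d+3\ell}d\Delta .
$$
Expanding $(\frac1{19}+\frac{18}{19})^{d+3\ell}=1$, and using $(19/18)^9<5/3$ and
Corollary~\ref{generators-cor}, we find
$$
\binom{d+3\ell}d\leq19^d\Big(\frac{19}{18}\Big)^{3\ell}
\leq19^d(22^d\Delta)^{1/3}\leq57^d\Delta^{1/3}.
$$
So $\binom{Y+2}2\leq114^d\Delta^{4/3}$, contrary to \eqref{Y}. The claim is
proved.

\smallskip
Form a digraph on $\{i\in\sigma\mid\alpha_i>Y\}$. Give the vertex $i$ the weight
$\omega_i=\alpha_i-Y$, and for $h\neq i$ draw an arc $i\rightarrow h$ if
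$\gamma^i_h>\omega_h$. A vertex $i$ and its out-neighbours have total weight at
most $|\gamma^i|\leq\rho D$. If there is no arc $i\rightarrow h$, then
$x^i_h\geq\alpha_h-\gamma^i_h\geq Y$. By the claim, any three vertices therefore
span an arc.

In a nonempty induced subdigraph, let $\omega^-(i)$ and $\omega^+(i)$ be the
total weights of the in-neighbours and of the out-neighbours of $i$. Since
$\sum_i\omega_i\,\omega^-(i)=\sum_i\omega_i\,\omega^+(i)$, some vertex has
$\omega^-(i)\leq\omega^+(i)$. Deleting this vertex and all its neighbours removes
weight at most $2\rho D$. After at most two such deletions nothing is left,
because a surviving vertex and the two chosen ones would span no arc. Thus
$\sum_i\omega_i\leq4\rho D$ and $|\alpha|\leq dY+4\rho D$. Now use \eqref{Y}.
\end{proof}

We can now prove the two main theorems. Recall that $B$ was defined in
\eqref{defB}.

\begin{theorem}\label{main-graded}
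Let $R$ be the quotient of a polynomial ring over $K$ by a nonzero standard
graded lattice ideal $I$.
\begin{itemize}
\item[\rm(a)] $\reg(R)\leq B$.
\item[\rm(b)] $\dim_KR_i$ is given by the Hilbert polynomial for $i\geq B-d+1$.
\item[\rm(c)] $I$ is generated in degrees at most $10dD+d$.
\end{itemize}
\end{theorem}

\begin{proof}
We first show that
\begin{equation}\label{shift}
|\pi|+|\alpha|\leq B\quad\text{whenever}\quad
\Tor_j^{S_\sigma}(J_{\sigma,\pi},K)_\alpha\neq0 .
\end{equation}
Put $y=y^\sigma(\pi)+\alpha$, so that $|\pi|+|\alpha|=\sum_{i\in\sigma}y_i$. We
check that $y_i\leq\min\{\rho\Delta,r\Delta_i\}$ for every $i\in\sigma$.

If $\alpha_i>0$, then by Lemma~\ref{betti}(a) some minimal generator has $i$-th
exponent $\alpha_i$, and Corollary~\ref{generators-cor} applies. If $\alpha_i=0$
and $\Delta_i>0$, then $y_i\leq1$ by \eqref{unit}, which is enough. Suppose that
$\alpha_i=0$ and $\Delta_i=0$. Then every $v_h$ with $h\neq i$ has $i$-th
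coordinate zero in the basis $\sigma$. So $y_i$ is an integer, and the $i$-th
coordinate of $\varepsilon$ lies in $(0,1)$. The definition of $\Pi_\sigma$ then
gives $y_i=0$.

Summing over $\sigma$ and using Lemma~\ref{circuits}(b), we get
$|\pi|+|\alpha|\leq\min\{\rho d\Delta,2r^2D\}$. The third bound in $B$ follows
from Lemma~\ref{triangle}, since $|\pi|\leq d$. This proves \eqref{shift}.

(a): Combine \eqref{shift} with Proposition~\ref{decomposition}(b).

(b): By Proposition~\ref{decomposition}(a) and the minimal free resolutions of
the $J_{\sigma,\pi}$, the function $\dim_KR_i$ is an integer combination of the
functions $\dim_K(S_\sigma)_{i-|\pi|-|\alpha|}$ with $\alpha$ as in
\eqref{shift}. Each of them is a polynomial in $i$ for $i-|\pi|-|\alpha|\geq1-d$.

(c): Apply Proposition~\ref{decomposition}(b) with $i=1$. By
Lemma~\ref{betti}(a) and Corollary~\ref{generators-cor}, one has
$|\alpha|\leq(j+1)\rho D$. So a minimal generator of $I$ has degree at most
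$d+\rho D+1$ if $j=0$, and at most $d+2\rho D$ if $j=1$.
\end{proof}

\begin{theorem}\label{main-affine}
Let $\cl\subset\bz^s$ be a lattice of rank $r\geq1$, let $k=s-r$, let $D$ be the
right-hand side of \eqref{opv}, and set
$$
N=\min\big\{5\min\{k+1,r\}^2D,\ \ 20(k+1)D+22^{k+1}D^{2/3}\big\}.
$$
Then $H^a_{I(\cl)}(i)$ is a polynomial in $i$ for $i\geq N-k$, and
$$
\sum_{j=0}^k(-1)^j\binom kjH^a_{I(\cl)}(i-j)=D\qquad\text{for all }i\geq N.
$$
Here $H^a_{I(\cl)}$ is zero on negative integers.
\end{theorem}

\begin{proof}
Take $n=s+1$ and $\cm=\{(a,-|a|)\mid a\in\cl\}$, so that $d=k+1$. The ideal
$I(\cm)$ is the homogenization of $I(\cl)$, and $H^a_{I(\cl)}(i)=\dim_KR_i$
\cite[Lemmas~2.4 and 4.1]{OPV}.

The map $(a,a_n)\mapsto(a+\cl,\,|a|+a_n)$ identifies $G$ with
$(\bz^s/\cl)\oplus\bz$. Hence $q=|T(\bz^s/\cl)|$, and we may take
$v_j=(\nu_j,1)$ for $j\leq s$ and $v_n=(0,1)$. So the number $D$ of
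Section~\ref{prelim} is the right-hand side of \eqref{opv}. Since $\Delta\leq D$
and $\rho\leq5d$, we have $B\leq N$. The first assertion now follows from
Theorem~\ref{main-graded}(b). By Proposition~\ref{decomposition}(a) the Hilbert
polynomial has leading term $Di^k/k!$, and this gives the second.
\end{proof}

The linear dependence on $D$ cannot be improved in any dimension.

\begin{example}\label{sharp}
Let $D\geq k+2$ and $I(\cl)=(t_1^D-t_2\cdots t_{k+1})\subset K[t_1,\ldots,t_{k+1}]$.
The generating series of $H^a_{I(\cl)}$ is $(1-z^D)/(1-z)^{k+2}$. So the
alternating sum in Theorem~\ref{main-affine} equals $\min\{i+1,D\}$ for $i\geq0$,
and it first reaches the degree $D$ at $i=D-1$. The homogenized ring has
regularity $D-1$.
\end{example}

\section{Toric ideals and sumsets}\label{applications-section}

We apply Theorem~\ref{main-graded} to the questions raised in \cite{CH,GSW,Stu2},
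keeping the notation of Section~\ref{prelim}.

\begin{corollary}\label{cubic}
A nonzero standard graded toric ideal of degree $D$ has regularity at most $2D^3$.
\end{corollary}

\begin{proof}
Deleting repeated columns of $A$ changes neither $R$ nor its regularity. After
this the ideal contains no linear form, so $r\leq D-1$ by the classical bound for
the degree of a nondegenerate variety. If now $r=0$, then $\reg(R)=0$. Otherwise
$\reg(R)+1\leq2(D-1)^2D+1\leq2D^3$.
\end{proof}

\begin{remark}
By Lemma~\ref{circuits}(b), at most $2rD$ variables occur in the binomials that
define $I(\cm)$. A quartic bound can therefore already be extracted from the
estimate $nrD/2$ of \cite{PS}.
\end{remark}

Let $P=\conv(v_1,\ldots,v_n)$, a polytope of dimension $k=d-1$. The ratio
$\Delta/D$ is the largest fraction of the volume of $P$ occupied by a simplex.
When this fraction is small, we reach the conjectured bounds. No normality or
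smoothness is assumed.

\begin{corollary}\label{symmetric}
{\rm(a)} If $D>5d^2\Delta$, then $\reg(R)\leq D-1$, and $\dim_KR_i$ is given by
the Hilbert polynomial for $i\geq D-d$.

{\rm(b)} The hypothesis of {\rm(a)} holds if $P$ is centrally symmetric and
$k\geq12$.

{\rm(c)} If $I(\cm)$ is a toric ideal without linear forms, $P$ is centrally
symmetric and $k\geq14$, then $\reg(I(\cm))\leq D-r+1$.
\end{corollary}

\begin{proof}
(a): In this case $B\leq5d^2\Delta\leq D-1$.

(b): We recall why $D\geq\binom k{\lfloor k/2\rfloor}\Delta$ for a centrally
symmetric polytope (cf. \cite{FR}). Place the origin of the affine hull of $P$ at
the centre. Let $p_0,\ldots,p_k$ be the vertices of a simplex in $P$, and let
$\lambda_0,\ldots,\lambda_k$ be the barycentric coordinates of the centre. The
polytope $\conv(\pm p_0,\ldots,\pm p_k)\subset P$ is a linear image of the
cross-polytope in $\br^{k+1}$, and the images of the facets cover almost every
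point of it twice. So its volume, divided by that of the simplex, is
$$
\frac12\sum_{\eta\in\{\pm1\}^{k+1}}|\eta_0\lambda_0+\cdots+\eta_k\lambda_k| .
$$
This function of $\lambda$ is convex and invariant under permutations. On the
hyperplane $|\lambda|=1$ it is therefore smallest when all the $\lambda_i$ are
equal, where its value is $\binom k{\lfloor k/2\rfloor}$. This number exceeds
$5(k+1)^2$ for $k\geq12$.

(c): For $k\geq14$ one has $\binom k{\lfloor k/2\rfloor}>10(k+1)^2$, and so
$\reg(R)<D/2$. It remains to see that $r\leq D/2$. Let $h_0+\cdots+h_mz^m$, with
$h_m\neq0$, be the numerator of the Ehrhart series of $P$. Its coefficients are
nonnegative and have sum $D$. The $v_j$ are distinct, so $h_1\geq n-d=r$. The sum
of two opposite vertices is a lattice point in the relative interior of $2P$, so
$m\geq d-2\geq3$ by Ehrhart reciprocity. Stanley's inequality
$h_0+h_1\leq h_{m-1}+h_m$ \cite{Sta} now gives $r\leq D/2$.
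\end{proof}

For a finite set $\ca\subset\bz^k$, write $i\ca$ for its $i$-fold sumset, and let
$\operatorname{sg}(\ca)$ be the monoid that it generates. The two statements below
hold for all large $i$, and \cite{GSW} bounds the points from which they hold.
The bound given there is $n^2\Delta-n+1$ for (a), and roughly the square of the
volume for (b).

\begin{corollary}\label{sumsets}
Let $\ca\subset\bz^k$ be a set of $n\geq k+2$ points whose differences generate
$\bz^k$. Let $\Delta$ be $k!$ times the largest volume of a simplex with vertices
in $\ca$. For every $i\geq5(k+1)^2\Delta$:
\begin{itemize}
\item[\rm(a)] the cardinality of $i\ca$ is given by Khovanskii's polynomial;
\item[\rm(b)] $i\ca=\bigcap_a\big(ia-\operatorname{sg}(a-\ca)\big)$, where $a$
runs over the vertices of $\conv(\ca)$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\cm$ be the lattice of relations among the vectors $(a,1)$, $a\in\ca$. Then
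$G=\bz^{k+1}$, the two meanings of $\Delta$ agree, and $\dim_KR_i$ is the
cardinality of $i\ca$. So (a) follows from Theorem~\ref{main-graded}(b).

In (b) the inclusion ``$\subset$'' is clear. Let $x$ belong to the intersection,
and let $f\in K[G]$ be the monomial with exponent $(x,i)$. For each vertex $a$,
the element $(x,i)+m(a,1)$ lies in $Q$ for some $m\in\bn$. The variables that
correspond to vertices generate an ideal of $R$ primary to the graded maximal
ideal $\mathfrak m$. Hence $(R+Rf)/R$ has finite length. As $R+Rf$ is
torsion-free, this quotient embeds in $H^1_{\mathfrak m}(R)$. By
Theorem~\ref{main-graded}(a) we have $i\geq\reg(R)$, so
$H^1_{\mathfrak m}(R)_i=0$. Therefore $f\in R$, that is, $x\in i\ca$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAJO} I. Aliev, G. Averkov, W. Jones and T. Oertel, Optimal proximity
bound and product function estimates in integer linear programming,
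arXiv:2606.13579.

\bibitem{ACH} I. Aliev, M. Celaya and M. Henk, Sparsity and integrality gap
transference bounds for integer programs, arXiv:2311.06605.

\bibitem{ACHW} I. Aliev, M. Celaya, M. Henk and A. Williams, Distance-sparsity
transference for vertices of corner polyhedra, SIAM J. Optim. {\bf 31} (2021),
200--216.

\bibitem{CH} G. Caviglia and K. Hilmer, Bounds for regularity of toric varieties
in terms of multiplicity, arXiv:2610.03368.

\bibitem{CGST} W. Cook, A. M. H. Gerards, A. Schrijver and \'E. Tardos,
Sensitivity theorems in integer linear programming, Math. Programming {\bf 34}
(1986), 251--264.

\bibitem{CG} M. J. Curran and L. Goldmakher, Khovanskii's theorem and effective
results on sumset structure, Discrete Anal. (2021), Paper No.~27.

\bibitem{Eis} D. Eisenbud, {\it The Geometry of Syzygies}, Graduate Texts in
Mathematics {\bf 229}, Springer, 2005.

\bibitem{EG} D. Eisenbud and S. Goto, Linear free resolutions and minimal
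multiplicity, J. Algebra {\bf 88} (1984), 89--133.

\bibitem{FR} I. F\'ary and L. R\'edei, Der zentralsymmetrische Kern und die
zentralsymmetrische H\"ulle von konvexen K\"orpern, Math. Ann. {\bf 122} (1950),
205--220.

\bibitem{GGG} I. Garc\'ia-Marco, P. Gimenez and M. Gonz\'alez-S\'anchez,
Castelnuovo--Mumford regularity of toric varieties with at most one singular
point, arXiv:2603.18162.

\bibitem{GSW} A. Granville, J. Smith and A. Walker, Improved stability for the
size and structure of sumsets, Comb. Theory {\bf 5} (2025); arXiv:2406.03275.

\bibitem{GLP} L. Gruson, R. Lazarsfeld and C. Peskine, On a theorem of
Castelnuovo, and the equations defining space curves, Invent. Math. {\bf 72}
(1983), 491--506.

\bibitem{HS} L. T. Hoa and J. St\"uckrad, Castelnuovo--Mumford regularity of
simplicial toric rings, J. Algebra {\bf 259} (2003), 127--146.

\bibitem{Kho} A. G. Khovanskii, Newton polyhedron, Hilbert polynomial, and sums
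of finite sets, Funct. Anal. Appl. {\bf 26} (1992), 276--281.

\bibitem{LPSX} J. Lee, J. Paat, I. Stallknecht and L. Xu, Improving proximity
bounds using sparsity, arXiv:2001.04659.

\bibitem{MP} J. McCullough and I. Peeva, Counterexamples to the Eisenbud--Goto
regularity conjecture, J. Amer. Math. Soc. {\bf 31} (2018), 473--496.

\bibitem{MS} E. Miller and B. Sturmfels, {\it Combinatorial Commutative Algebra},
Graduate Texts in Mathematics {\bf 227}, Springer, 2005.

\bibitem{OPV} L. O'Carroll, F. Planas-Vilanova and R. H. Villarreal, Degree and
algebraic properties of lattice and matrix ideals, SIAM J. Discrete Math.
{\bf 28} (2014), 394--427; arXiv:1303.5382.

\bibitem{PS} I. Peeva and B. Sturmfels, Syzygies of codimension $2$ lattice
ideals, Math. Z. {\bf 229} (1998), 163--194.

\bibitem{She} G. C. Shephard, Combinatorial properties of associated zonotopes,
Canad. J. Math. {\bf 26} (1974), 302--321.

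\bibitem{Sta} R. P. Stanley, On the Hilbert function of a graded Cohen--Macaulay
domain, J. Pure Appl. Algebra {\bf 73} (1991), 307--314.

\bibitem{Stu1} B. Sturmfels, {\it Gr\"obner Bases and Convex Polytopes},
University Lecture Series {\bf 8}, Amer. Math. Soc., 1996.

\bibitem{Stu2} B. Sturmfels, Equations defining toric varieties, in
{\it Algebraic Geometry, Santa Cruz 1995}, Proc. Sympos. Pure Math. {\bf 62},
Part~2, Amer. Math. Soc., 1997, 437--449.

\end{thebibliography}

\end{document}
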